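# Incremental $k$-edge-connectivity in inverse-Ackermann time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every fixed $k$, the $k$-edge-connected components of an undirected graph can be maintained under edge insertions in inverse-Ackermann amortized time. Starting from the edgeless graph on $n$ vertices, our data structure processes $m$ insertions and $q$ pairwise queries in total time $O_k((n+m+q)\,\alpha(n))$. It is randomized, but its answers are always correct. A bound of this form was previously known only for $k\le 3$. The best amortized bounds were $O(\log n)$ for $k=4$, $O(\log^2 n)$ for $k=5$, and $n^{o(1)}$ for larger $k$.

## 1 Introduction

**Edge connectivity.** Two vertices of an undirected graph are *$k$-edge-connected* if they cannot be separated by removing fewer than $k$ edges. This is an equivalence relation, and its classes are the *$k$-edge-connected components* of the graph. For $k\ge 3$ a class need not induce a connected subgraph, because the paths joining two of its vertices may run through other classes.

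**Computing the components.** Linear-time algorithms for $k\le 3$ are classical. The case $k=4$ was solved by Nadara et al. [17] and by Georgiadis et al. [10], and the case $k=5$ by Kosinas [14]. Korhonen [13] then gave a linear-time algorithm for every fixed $k$.

**Incremental edge connectivity.** In the incremental problem, edges arrive one at a time, interleaved with queries asking whether two given vertices are $k$-edge-connected. For $k=1$ this is the union-find problem, whose amortized complexity over $\Theta(n)$ operations is $\Theta(\alpha(n))$ [8, 21]. Here $\alpha$ is the inverse Ackermann function. The following is known for larger $k$.

- Inverse-Ackermann bounds were obtained by Westbrook and Tarjan [22] for $k=2$, and by Galil and Italiano [9] and La Poutré [15] for $k=3$.
- For $k=4$, Dinitz and Westbrook [7] achieved total time $O(m+q+n\log n)$. They also treated arbitrary $k$ under the assumption that the graph is already $(k-1)$-edge-connected.
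- For $k=5$, Dinitz and Nossenson [6] achieved total time $O(m+q+n\log^2 n)$.
- For $k\ge 6$, the best bound we are aware of is $n^{o(1)}$ per operation, from the fully dynamic data structure of Jin and Sun [12]. Chalermsook et al. [2] solved the offline problem, in which all operations are known in advance, in near-linear time. No fully dynamic data structure can be faster than $\Omega(\log n)$ per operation [19].
- There are also incremental algorithms for the global edge connectivity [11] and the global vertex connectivity [1] of a graph. These do not answer pairwise queries.

To our knowledge, it has remained open whether the inverse-Ackermann bound extends to any $k\ge 4$.

**Our contribution.** We prove that it extends to all of them.

**Theorem 1.1.** *For every $k\in\mathbb N$ there is a randomized data structure that maintains an initially edgeless $n$-vertex multigraph under edge insertions, and answers whether two given vertices are $k$-edge-connected. The answers are always correct. The initialization, $m$ insertions and $q$ queries take total time $O_k((n+m+q)\,\alpha(n))$, both in expectation and with high probability.*

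The notation $O_k(\cdot)$ hides a computable function of $k$. Union-find is the special case in which edges arrive in bundles of $k$ parallel copies, so the dependence on $n$ matches the classical lower bound. The answers reveal nothing about the random choices, so the operations may depend on earlier answers.

**Applications.** Running the data structure for all thresholds up to $k$ gives the exact edge connectivity of any pair whenever it is below $k$. Moreover, the components are stored explicitly in a union-find structure. This yields an analogue of the bottleneck property of minimum spanning trees.

**Corollary 1.2.** *Given a graph whose edges are sorted by cost, one can compute in expected time $O_k((n+m)\,\alpha(n))$ an edge-labelled forest on its vertices with the following property. Two vertices are $k$-edge-connected through edges of cost at most $c$ if and only if the forest joins them by a path with all labels at most $c$.*

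*Proof.* Insert the edges in order. Whenever two components are united, add a forest edge between a vertex of each, labelled with the current cost. ∎

**Organization.** Section 2 is an overview, and Section 3 contains the preliminaries. In Section 4 we bound how often minimum cuts change in a growing graph. Section 5 introduces *atoms*, which summarize how a set of vertices is connected through the rest of the graph. Section 6 develops the *refresh* operation, and Section 7 assembles the data structure. We conclude in Section 8. Appendix A proves an auxiliary lemma.

## 2 Overview

Choose a set $Y$ of vertices, called *pins*. For every bipartition of $Y$ that can be realized by a cut with fewer than $k$ edges, select one minimum cut. The selected cuts divide the vertices into *$Y$-parts*. If all vertices are pins, the parts are the $k$-edge-connected components.

We maintain the parts for nested pin sets $V=Y_0\supseteq Y_1\supseteq\cdots$, where $Y_j$ has about $n/s_j$ vertices and
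$$s_j:=2^{j(j+1)/2}.$$
We show that level $j$ changes $2^{O_k(j+1)}n/s_j$ times in total, and that each change costs $2^{O_k(j+1)}$ union-find operations. The sum over all levels is $O_k(n)$.

Contracting the parts gives a vertex sparsifier in the sense of Chalermsook et al. [2]. Hierarchies of such sparsifiers, built on expander decompositions, were introduced by Jin and Sun [12].

### 2.1 Why levels rarely change

Read the insertions backwards, as deletions. Then a well-linked decomposition in the style of [2, 3] only needs to be refined, and it is refined $O_k(|Y|)$ times. Hence only $O_k(|Y|)$ insertions change the *value* of a selected cut.

The cuts themselves may change much more often. Consider a path of length $\ell$ between two pins, and double its edges one by one in the order in which the algorithm prefers to cut them. The selected cut is destroyed $\ell$ times. With a random order of preference, it is destroyed only $O(\log\ell)$ times in expectation.

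The Recourse Lemma extends this observation to all graphs, using backwards analysis [20]. It holds for all pin sets simultaneously. This matters because the pins of one level depend on the random cuts of the level above.

### 2.2 Why changes are cheap

A cut with fewer than $k$ edges can split off only a small portion of a part $P$ of level $j+1$, measured in the graph in which the parts of level $j-1$ are contracted. This is a form of unbreakability [5]. As in [13], it lets us find cuts inside $P$ by local search.

To evaluate such a cut, we also need the cost of completing it outside $P$. The boundary of $P$ may be large, but these costs decompose into constant-size *atoms*, and each vertex lies in $O_k(1)$ of them. An insertion can change atoms far from the new edge. However, cut values only grow, and a potential function pays for these changes.

## 3 Preliminaries

We fix $k\ge2$, and from now on $O(\cdot)$ hides factors depending on $k$. We work in the word RAM model with access to uniform random integers. Logarithms are binary.

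**Graphs.** Graphs have vertex set $V$ with $|V|=n$, and may have parallel edges but no loops. An unqualified *component* is a connected component. For $X\subseteq V$, let $E(X)$ be the set of edges with both ends in $X$, let $\delta(X)$ be the set of edges with exactly one end in $X$, and let $d(X)=|\delta(X)|$. We call $X$ *thin* if $d(X)<k$, and *connected* if $G[X]$ is connected. The *trace* of $X$ on a set $Y$ is $X\cap Y$.

**Optimal sets.** Let $N=kn$. We will insert at most $N$ edges. Choose a uniformly random permutation $\pi$ of $\{1,\dots,N\}$. The $t$-th inserted edge has *rank* $\pi(t)$ and weight $1+2^{\pi(t)-N-1}$. We write $w(S)$ for the total weight of an edge set $S$. Distinct edge sets have distinct weights. They are compared first by size and then by the highest rank in their symmetric difference.

A set $X$ is *$Y$-optimal* if it minimizes $w(\delta(X))$ among the sets with the same trace on $Y$. It is then also $Y'$-optimal for every $Y'\supseteq Y$, and so is its complement. A *$Y$-optimal version* of $X$ is a $Y$-optimal set $X^\circ$ with the same trace on $Y$. Note that $d(X^\circ)\le d(X)$.

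Two vertices lie in the same *$Y$-part* if no thin $Y$-optimal set contains exactly one of them. Every part lies within a component, and a component that avoids $Y$ is a single part. Let $F(Y)$ be the set of edges joining different parts. Let $B(Y)$ consist of $Y$ and the ends of the edges in $F(Y)$.

**Fact 3.1.** *Let $X$ be thin and let $P$ be a $Y$-part. Then $X\cap P$ or $P\setminus X$ is contained in a set $D$ that lies within one component, avoids $Y$, and has $d(D)<2k$.*

*Proof.* A $Y$-optimal version $X^\circ$ of $X$ contains $P$ or avoids it. Let $D$ be the intersection of $X\triangle X^\circ$ with the component containing $P$. ∎

A new edge $uv$ is *$Y$-neutral* if $u$ and $v$ lie in the same $Y$-part, or if the component of one of them avoids $Y$. It is then also neutral for all subsets of $Y$.

**Fact 3.2.** *Suppose that an edge $e=uv$ is inserted.*

1. *If $e$ is $Y$-neutral, then the same traces on $Y$ have thin optimal sets before and after the insertion, and their cuts are unchanged. Thus $F(Y)$ is unchanged. So are the parts, except that a component avoiding $Y$ joins the part of the other end of $e$.*
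2. *If $u,v\in Y$, then every thin $Y$-optimal set of the new graph was thin and $Y$-optimal before. Thus parts can only merge, and $B(Y)$ can only shrink.*

*Proof.* Cut weights do not decrease. In the first case, a thin optimal set does not separate $u$ from $v$, once a component avoiding $Y$ has been moved to the side of the other end. So this set remains optimal. In the second case, whether $e$ is cut depends only on the trace on $Y$. ∎

**Important cuts.** We use the standard bound on important cuts ([16]; see [4, Section 8.2]) in the following form. For distinct vertices $x,t$ and an integer $\ell$, there is a family of at most $4^\ell$ sets, each avoiding $t$ and having at most $\ell$ boundary edges, such that every connected $X$ with $x\in X$, $t\notin X$ and $d(X)\le \ell$ is contained in a member of the family. Join a new vertex $t$ to every vertex of a set $B$, and take the union of this family. This gives the next lemma.

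**Lemma 3.3.** *For every vertex $x$, set $B$ and integer $\ell$, there is a set $U$ with $d(U)+|U\cap B|\le \ell4^\ell$ that contains every connected $X\ni x$ with $d(X)+|X\cap B|\le\ell$.*

**Marks.** The pin sets will contain the following evenly spread sets, which we construct in Appendix A.

**Lemma 3.4.** *During at most $N$ insertions into an edgeless graph, one can deterministically maintain growing sets $V=Z_0\supseteq Z_1\supseteq\cdots$ in total time $O(n\alpha(n))$, so that for every $j$:*

1. *$|Z_j|\le n/s_j$;*
2. *$|Z_j\cap D|\le 2^{j+4}\,(|Z_{j+1}\cap D|+d(D)+1)$ for every set $D$ within one component; and*
3. *each insertion adds $O(j)$ vertices to $Z_j$.*

**The core statement.** It suffices to handle edges between different $k$-edge-connected components.

**Lemma 3.5.** *Fix a sequence of insertions in which the ends of each edge are not $k$-edge-connected when it arrives. Then the $k$-edge-connected components can be maintained online in a union-find structure in total time $O(n\alpha(n))$, both in expectation and with high probability.*

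Theorem 1.1 follows. An edge whose ends are already $k$-edge-connected lies in no cut of size less than $k$, now or later, so it can be discarded. This test and a query each take two find operations.

As in the sparse certificates of [18], each remaining edge can be added to one of $k$ forests, since otherwise its ends would be joined by $k$ edge-disjoint paths. We therefore assume that $|E(D)|\le k|D|$ for all $D\subseteq V$. In particular, there are at most $N$ edges.

## 4 Optimal cuts in a growing graph

### 4.1 Rounding Lemma

The first lemma does not involve weights. Its proof runs the well-linked decomposition of [2, 3] backwards in time.

**Lemma 4.1 (Rounding Lemma).** *Let $G_0\subseteq\dots\subseteq G_m$ be multigraphs on $V$, each obtained from the previous one by adding an edge, and let $Y\subseteq V$. There is a set $R$ of $O(|Y|)$ edges with the following property. For every $t$ and every set $X$ that is thin in $G_t$, there is a set $X'$ with*
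$$X'\cap Y=X\cap Y,\qquad d_{G_t}(X')\le d_{G_t}(X),\qquad \delta_{G_{t+1}}(X')\subseteq R,$$
*where $G_{m+1}=G_m$.*

*Proof.* We process $t=m,\dots,0$ and refine a partition of $V$, initially $\{V\}$. For a class $P$ and $S\subseteq P$, let $\ell_P(S)$ be $k|S\cap Y|$ plus the number of edges of $G_t$ between $S$ and $V\setminus P$. The *load* of $P$ is $\ell_P(P)$.

At time $t$, as long as possible, split a class $P$ into two sets $P_1,P_2$ such that the number $c$ of edges between them satisfies
$$c<\min\{k,\ \ell_P(P_1),\ \ell_P(P_2)\}.$$
With each split, add these $c$ edges to $R$, together with the edge of $G_{t+1}$ that is not in $G_t$, if there is one. When time $t$ has been processed, every edge of $G_{t+1}$ between different classes is in $R$.

To count the splits, give a class of load $\ell$ the potential
$$\varphi(\ell)=\begin{cases}3^\ell&\text{if }\ell\le 2k,\\ 9^k(\ell-2k+1)&\text{if }\ell\ge 2k.\end{cases}$$
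Deleting an edge does not increase the total potential. A split replaces a load $\ell$ by loads $a,b\le \ell-1$ with $a+b\le \ell+2k-2$. There are three cases.

- If $\ell\le 2k$, then $\varphi(a)+\varphi(b)\le \frac23\varphi(\ell)$.
- If $a,b\ge 2k$, then $\varphi(a)+\varphi(b)\le\varphi(\ell)-9^k$.
- If $\ell>2k$ and, say, $b<2k$, then $\varphi(a)\le\varphi(\ell)-9^k$ and $\varphi(b)<9^k$.

So every split decreases the potential, and there are at most $\varphi(k|Y|)$ splits. If $Y=\emptyset$ there are none. Hence $|R|=O(|Y|)$.

Now suppose that a thin set $X$ divides a class $P$ of the final partition at time $t$ into $P_1$ and $P_2$, with $c<k$ edges between them. No split is available, so without loss of generality $\ell_P(P_2)\le c$. Then $P_2$ avoids $Y$, and moving $P_2$ to the side of $P_1$ does not increase the cut. Doing this for every class produces $X'$. ∎

### 4.2 Sparsity Lemma

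Call an edge *fixed* if both its ends are in $Y$. An edge $e$ is a *$Y$-leader* of $G$ if, for some thin $Y$-optimal set $X$, it has the highest rank among the non-fixed edges of $\delta(X)$. Let $G^r$ be obtained from $G$ by replacing every non-fixed edge of rank greater than $r$ with $k$ parallel copies.

**Lemma 4.2.** *Let $e$ be a leader of rank $r$, with $X$ as above. Then $X$ is thin in $G^r$, and every $X'$ with $X'\cap Y=X\cap Y$ and $d_{G^r}(X')\le d_{G^r}(X)$ has $e\in\delta(X')$.*

*Proof.* No edge of $\delta(X)$ is replaced, so $X$ is thin in $G^r$. Hence $X'$ is thin there too, and it cuts no replaced edge. Thus in $G$ the cut $\delta(X')$ is no larger than $\delta(X)$, it has the same fixed edges, and its other edges have rank at most $r$. If it avoided $e$, it would be lighter than $\delta(X)$. ∎

**Lemma 4.3 (Sparsity Lemma).** *For every choice of ranks and all $Y,D\subseteq V$, the number of edges of $F(Y)$ with an end in $D$ is $O(|Y\cap D|+d(D))$.*

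*Proof.* First let $D=V$. The graphs $G=G^N\subseteq\dots\subseteq G^1$ occur in a single sequence of insertions. By Lemmas 4.1 and 4.2, there are $O(|Y|)$ leaders.

Add the ends of all leaders to $Y$, and repeat this with the enlarged set, $k$ times in total. The resulting set $Y^*$ has size $O(|Y|)$. A thin $Y$-optimal set $X$ remains optimal throughout, and each round fixes another edge of $\delta(X)$ until all of them are fixed. Hence every set with the same trace on $Y^*$ cuts all of $\delta(X)$. So $F(Y)$ is contained in the set $R$ that Lemma 4.1 provides for $G$ and $Y^*$.

For general $D$, let $Y_D$ consist of $Y\cap D$ and the vertices of $D$ incident with $\delta(D)$. If $X$ is thin and $Y$-optimal in $G$, then $X\cap D$ is thin and $Y_D$-optimal in $G[D]$. Apply the first case to $G[D]$, and add the edges of $\delta(D)$. ∎

In particular, we may fix a constant $K=O(1)$ such that
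$$|D\cap B(Y)|\le K\qquad\text{whenever } D\cap Y=\emptyset\text{ and }d(D)<2k. \tag{1}$$

**Corollary 4.4.** *For every vertex $x$, we have $|F(Y\cup\{x\})\setminus F(Y)|=O(1)$.*

*Proof.* Let $X$ be thin and $(Y\cup\{x\})$-optimal, and let $X^\circ$ be a $Y$-optimal version of it. Write $X\triangle X^\circ=D_x\cup D'$, where $D_x$ is the component of $G[X\triangle X^\circ]$ containing $x$ (empty if there is none) and $D'$ is the rest. Every edge of $\delta(D')$ lies in exactly one of $\delta(X)$ and $\delta(X^\circ)$. Therefore
$$w(\delta(X\triangle D'))+w(\delta(X^\circ\triangle D'))=w(\delta(X))+w(\delta(X^\circ)).$$
Since $D'$ avoids $Y\cup\{x\}$, optimality forces equality term by term, so $\delta(D')=\emptyset$. Thus $\delta(X)\subseteq F(Y)\cup\delta(D_x)$.

All possible sets $D_x$ lie in the set $U$ given by Lemma 3.3 for $x$, $B=Y$ and $\ell=2k$. Apply Lemma 4.3 to $Y\cup\{x\}$ and $U$. ∎

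### 4.3 Recourse Lemma

Let $G_0\subseteq G_1\subseteq\cdots$ be the graphs produced by the fixed sequence of insertions. An edge is *$Y$-relevant* if it belongs to $F(Y)$ in some $G_t$, or if it is not $Y$-neutral when inserted. Enlarging $Y$ preserves relevance.

**Lemma 4.5 (Recourse Lemma).** *For every constant $c$, the following holds with probability at least $1-n^{-c}$. For all $s\ge1$ and all $Y\subseteq V$ with $|Y|\le n/s$, the number of $Y$-relevant edges is $O\big((n/s)\log^k(2s)\big)$.*

*Proof.* Let $L(Y)$ be the set of edges that are $Y$-leaders of some $G_t$.

**Claim 4.6.** *With probability at least $1-n^{-c}$, every nonempty $Y$ satisfies $|L(Y)|=O(|Y|\log(6N/|Y|))$.*

*Proof of the claim.* Fix $Y$ and put $y=|Y|$. Reveal which positions in the sequence receive the ranks $N,N-1,\dots,1$, in this order. Just before rank $r$ is revealed, the graphs $G_0^r\subseteq G_1^r\subseteq\cdots$ are determined. Adding parallel copies one at a time, we apply Lemma 4.1 to them. This gives a set $R_r$ of at most $a=Cy$ edges, where $C$ is a positive integer constant.

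Let $I_r$ indicate that rank $r$ goes to an edge of $R_r$. By Lemma 4.2, a leader of rank $r$ belongs to $R_r$, so $|L(Y)|\le\sum_r I_r$. Rank $r$ goes to a uniformly random one of the $r$ remaining positions, so $I_r=1$ has conditional probability at most $a/r$. Hence
$$\mathbb E\big[2^{|L(Y)|}\big]\le\prod_{r=1}^N\Big(1+\frac ar\Big)=\binom{N+a}{a}\le(6N/y)^{Cy}.$$
By Markov's inequality, $|L(Y)|$ exceeds $(C+c+2)\,y\log(6N/y)$ with probability at most $(6N/y)^{-(c+2)y}$. There are at most $(6N/y)^y$ sets of size $y$, and $(6N/y)^y\ge 6N$. A union bound proves the claim. ◁

Assume the conclusion of the claim. Add the ends of all edges of $L(Y)$ to $Y$, and repeat this with the enlarged set, $k$ times in total. The function $y\log(6N/y)$ is increasing for $y\le N$. So each round multiplies an upper bound on the size, starting from $n/s$, by $O(\log(2s))$. The final set $Y^*$ has size $O((n/s)\log^k(2s))$.

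Let $R$ be given by Lemma 4.1 for $Y^*$ and the graphs $G_t$. We show that it contains every $Y$-relevant edge.

Let $X$ be thin and $Y$-optimal in $G_t$, and let $X'$ be as in Lemma 4.1. All edges of $\delta_{G_t}(X)$ have both ends in $Y^*$, so $\delta_{G_t}(X')=\delta_{G_t}(X)$. Thus $\delta_{G_t}(X)\subseteq R$, and $X\triangle X'$ is a union of components avoiding $Y^*$.

If the next edge is not $Y$-neutral, then its ends are separated by some such $X$, and their components meet $Y$. So $X'$ separates them as well, and the edge is in $R$. ∎

## 5 Atoms

A *region* is a pair $(P,B)$, where $P$ lies within one component and the *boundary* $B\subseteq P$ contains every vertex of $P$ with a neighbor outside $P$. We regard a $Y$-part $P$ as a region with boundary $B_P=B(Y)\cap P$.

For $W\subseteq B$, define the following minima over all $X\subseteq V$ with $X\cap B=W$:
$$g(W)=\min d(X),\qquad \mathrm{in}(W)=\min|\delta(X)\cap E(P)|,\qquad \mathrm{out}(W)=\min|\delta(X)\setminus E(P)|.$$
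A set attaining $g(W)$ is a *witness* of $W$. The choices on $P\setminus B$ and on $V\setminus P$ are independent. So $g=\mathrm{in}+\mathrm{out}$, and a witness attains all three minima.

The three functions are invariant under $W\mapsto B\setminus W$ and subadditive on disjoint sets. Also, $g(W)\ge1$ unless $W\in\{\emptyset,B\}$.

**Definition.** A nonempty set $W\subseteq B$ is an *atom* if $|W|\le K$, $g(W)<k$, and $g(W)<g(W_1)+g(W_2)$ for every partition of $W$ into two nonempty sets.

**Lemma 5.1.** *The following hold in every region.*

1. *Every $W\subseteq B$ with $|W|\le K$ and $g(W)<k$ can be partitioned into at most $k$ atoms whose values of $g$ and $\mathrm{out}$ add up to $g(W)$ and $\mathrm{out}(W)$.*
2. *Every atom has a connected witness, and every vertex lies in at most $\Lambda=O(1)$ atoms.*

*Proof.* For the first point, split $W$ as long as this preserves the sum of the values of $g$. Since $\mathrm{in}$ and $\mathrm{out}$ are both subadditive, their sums are preserved too. Every resulting set other than $B$ has $g\ge1$, so there are at most $k$ of them.

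For the second point, take a witness and delete those of its components that avoid $B$. If two components remained, they would give a forbidden partition of the atom. So the witness is connected. By Lemma 3.3 with $\ell=k+K$, the atoms containing a given vertex are all subsets of one set of size $O(1)$. ∎

Put $\Gamma=2(K\Lambda+1)$. Let $\Phi(Y)$ be the sum of $\Gamma^{k-g(W)}$ over all atoms $W$ of all $Y$-parts. We say that an atom *changes* if it appears, disappears, or gets a new value of $g$ or $\mathrm{out}$.

**Lemma 5.2 (Atom Lemma).** *Suppose that we insert an edge $e$ that is $Y$-neutral or has both ends in $Y$. Let $\mu$ be the decrease in the number of $Y$-parts, plus the number of edges of $F(Y)\cup\{e\}$ that are not in $F(Y)$ afterwards. Then the number of changed atoms plus the increase of $\Phi(Y)$ is at most $O(\mu)$.*

*Proof.* If an end of $e$ lies in a component avoiding $Y$, no atom changes. Otherwise every old part, with its old boundary, is still a region in the new graph $G'$. We first pass to $G'$ while keeping these regions, and then merge them.

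**Claim 5.3.** *In the first stage, $\Phi$ decreases by at least the number of changed atoms.*

*Proof of the claim.* Neither $\mathrm{in}$ nor $\mathrm{out}$ decreases. So an old atom changes only if its value of $g$ increases. Call such an atom *raised*.

Let $W'$ be a new atom. In the old graph, Lemma 5.1 partitions $W'$ into at least two atoms, each of strictly smaller value. One of them is raised, as otherwise $W'$ would not be an atom in $G'$. Charge $W'$ to it.

A raised atom of old value $g$ receives at most $K\Lambda$ charges. It is therefore replaced by at most $K\Lambda+1$ atoms, including itself, each of value at least $g+1$. The potential drops by at least $\Gamma^{k-g}/2\ge K\Lambda+1$. ◁

**Claim 5.4.** *Suppose that a new part $P$ is the union of $p\ge2$ old parts $P_1,\dots,P_p$, and that $f$ edges of $G'$ join different ones among them. Then replacing these regions by $P$ changes $O(p+f)$ atoms.*

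*Proof of the claim.* Call these $f$ edges *dead*. Let $B_i$ be the old boundary of $P_i$, and let $B^*=\bigcup_i B_i$. Then $B_P\subseteq B^*$, and $B^*\setminus B_P$ consists of ends of dead edges. If $|B_P|\le 2K$, then $|B^*|\le 2K+2f$ and the claim follows from Lemma 5.1. So assume $|B_P|>2K$.

By Fact 3.1 in $G'$ and (1) in the old graph, every thin set $X$ of $G'$ satisfies
$$|X\cap B^*|\le K\quad\text{or}\quad|B^*\setminus X|\le K.\tag{2}$$
Call $b\in B_i$ *exceptional* if one of the following holds:

1. $|B_i|\le 2K$;
2. $b$ lies in a connected thin set $X$ with $|X\cap B^*|\le K$ that contains an end of a dead edge;
3. $b$ lies in a connected thin set $X$ with $|X\cap B^*|\le K$ that meets two of $P_1,\dots,P_p$.

There are $O(p)$ vertices of the first kind. By Lemma 3.3, there are $O(f)$ of the second kind.

For each vertex of the third kind, choose a path inside its set $X$ that joins two different sets $P_i$. By Lemma 3.3, every vertex of $G'$ lies on $O(1)$ chosen paths. Any two old parts are separated by a union of old parts with at most $k$ boundary edges in $G'$. So every collection of at least two sets $P_i$ can be divided into two nonempty groups with $O(1)$ chosen paths between them. Dividing recursively shows that there are $O(p)$ paths.

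It remains to show that atoms without exceptional vertices do not change. Let $b\in B_i$ be non-exceptional. Let $X\ni b$ be connected and thin, with $|X\cap B_i|\le K$ or $|X\cap B_P|\le K$. Both boundaries have more than $2K$ vertices, so (2) gives $|X\cap B^*|\le K$. Hence $X\cap P\subseteq P_i$, and $X$ contains no end of a dead edge. It follows that
$$X\cap B_i=X\cap B_P\qquad\text{and}\qquad\delta(X)\cap E(P_i)=\delta(X)\cap E(P).$$

Now let $W$ be an atom before or after the merge, with no exceptional vertex. Applying the above to its connected witness gives $W\subseteq B_i\cap B_P$ for some $i$. Next apply it to the components of witnesses of the subsets of $W$. This shows that $g$ and $\mathrm{out}$ agree in the two regions on every subset of $W$ that has $g<k$ in either region. So $W$ does not change. ◁

Each change in the second stage increases $\Phi$ by $O(1)$. The two claims prove the lemma. ∎

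## 6 The refresh operation

### 6.1 The hierarchy

We maintain pin sets $V=Y_0\supseteq Y_1\supseteq\cdots$, which are eventually empty. From now on, write $F_j=F(Y_j)$ and $B_j=B(Y_j)$, and call the $Y_j$-parts the *parts of level $j$*. The parts of level $-1$ are the single vertices, with $F_{-1}=E(G)$ and $Y_{-1}=B_{-1}=V$.

Section 7 keeps the following invariants for all $j\ge0$.

- **(NEST)** $B_{j+1}\subseteq Y_j$.
- **(DENS)** $|Y_j\cap D|=O(2^j)\cdot(|Y_{j+1}\cap D|+d(D)+1)$ for every set $D$ within one component.

Fix $j\ge0$ for the rest of this section. A quantity is *$j$-bounded* if it is at most $2^{O(j+1)}$. We call the parts of level $j-1$ *cells*, and the parts of level $j+1$ *parents*. The *cell graph* has the cells as vertices and $F_{j-1}$ as edges. The *volume* of a set $X$ is $|X\cap B_{j-1}|$ plus the number of ends of edges of $F_{j-1}$ in $X$, counted with multiplicity.

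**Lemma 6.1.** *There is a $j$-bounded number $q_j$ such that every set $D$ within one component with $D\cap Y_{j+1}=\emptyset$ and $d(D)<2k$ has volume at most $q_j$.*

*Proof.* For $j\ge1$, two applications of (DENS) show that $|Y_{j-1}\cap D|$ is $j$-bounded. Now use Lemma 4.3. For $j=0$, (DENS) bounds $|D|$, and $|E(D)|\le k|D|$. ∎

We use only two properties of the cells: Lemma 6.1, and the fact that every thin $Y_{j-1}$-optimal set is a union of cells.

**Remark 6.2.** Suppose that we insert an edge between two vertices of $Y_{j-1}$ in different cells, add it to $F_{j-1}$, and keep the old cells. Both properties still hold. The first follows from Lemma 4.3 in the old graph, and the second from Fact 3.2. So level $j$ may be updated before level $j-1$.

### 6.2 Local cuts

Fix a parent $P$.

**Definition.** A *local cut* consists of a nonempty union of cells $X\subseteq P$ of volume at most $q_j$, and a partition $\mathcal A$ of $X\cap B_P$ into at most $k$ atoms of $P$, such that its *cost*
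$$|\delta(X)\cap E(P)|+\sum_{W\in\mathcal A}\mathrm{out}(W)$$
is less than $k$. We usually denote it just by $X$.

A local cut is *primitive* if its cells are connected through edges of the cell graph and shared atoms of $\mathcal A$. It is *optimal* if $X$ minimizes $w(\delta(X)\cap E(P))$ among the subsets of $P$ with the same trace on $Y_j$.

**Lemma 6.3.**

1. *Every local cut $X$ extends to a set $\widetilde X$ with $\widetilde X\cap P=X$ and $d(\widetilde X)$ at most the cost of $X$. If $X$ is optimal, then $\widetilde X$ can be chosen $Y_j$-optimal.*
2. *Let $\widetilde X$ be a thin union of cells. Then $\widetilde X\cap P$ or $P\setminus\widetilde X$ is a disjoint union of at most $k$ primitive local cuts of total cost at most $d(\widetilde X)$. If $\widetilde X$ is $Y_j$-optimal, then all of them are optimal.*

*Proof.* For the first point, complete $X$ outside $P$ with minimum weight. By subadditivity, this cuts at most $\sum_{W\in\mathcal A}\mathrm{out}(W)$ edges outside $E(P)$. Since $B_P\subseteq Y_j$, a set is $Y_j$-optimal exactly when it is optimal on $E(P)$ and on the remaining edges separately.

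For the second point, apply Fact 3.1, (1) and Lemma 6.1. One of the two sides has volume at most $q_j$ and contains at most $K$ vertices of $B_P$. Partition its trace on $B_P$ into atoms by Lemma 5.1. Unless the side is empty, this gives a local cut of cost at most $d(\widetilde X)$.

Split this local cut into its primitive pieces. By the first point, a piece of cost $0$ is all of $P$, so there are at most $k$ pieces. No edges join different pieces, so improving one of them would improve their union. ∎

The *signature* of a cell is the set of optimal primitive local cuts that contain it. A *flip set* is a union of cells that is connected in the cell graph, avoids $Y_j$, has volume at most $q_j$, and has fewer than $2k$ boundary edges. By (NEST), it lies in one parent.

Let $P'\subseteq P$ be a part of level $j$, and let $W\subseteq B_{P'}$. A *cover* of $W$ is a family of at most $k$ primitive local cuts whose traces on $B_{P'}$ are nonempty and partition either $W$ or $B_{P'}\setminus W$.

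**Lemma 6.4.**

1. *Two cells of $P$ lie in the same part of level $j$ if and only if they have the same signature.*
2. *A local cut $X$ is not optimal if and only if $w(\delta(X\triangle D)\cap E(P))<w(\delta(X)\cap E(P))$ for some flip set $D\subseteq P$ that meets $X$ or is adjacent to it.*
3. *In the region $P'$, the value $g(W)$ equals the minimum total cost of a cover of $W$, provided either number is less than $k$. In that case, if $X$ is the union of a cheapest cover, then $\mathrm{out}(W)=g(W)-|\delta(X)\cap E(P')|$.*

*Proof.* The first point is immediate from Lemma 6.3.

For the second, suppose that $X$ is not optimal. Extend it to a thin set $\widetilde X$, take a $Y_j$-optimal version $\widetilde X^\circ$, and put $D=(\widetilde X\triangle\widetilde X^\circ)\cap P$. This is a union of cells that avoids $Y_j$, and hence avoids $B_P$. So $d(D)<2k$, and $D$ has volume at most $q_j$. Replacing $X$ by $X\triangle D$ decreases the weight on $E(P)$. The change is additive over the components of $D$ in the cell graph, so one of them decreases the weight. Its boundary contains an edge of $\delta(X)$. The converse is clear.

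For the third, the union of the extensions of a cover has trace $W$ or $B_{P'}\setminus W$. So $g(W)$ is at most the cost of any cover. Conversely, suppose $g(W)<k$. A $B_{P'}$-optimal witness of $W$ is a union of cells, because $B_{P'}\subseteq Y_{j-1}$. Apply Lemma 6.3 to it and discard the pieces that avoid $B_{P'}$. This gives a cover of cost at most $g(W)$. Finally, the union of the extensions of a cheapest cover is a witness of $W$ or of its complement, which gives the formula for $\mathrm{out}(W)$. ∎

Call $P'$ *narrow* if $|B_{P'}|\le K+q_j$. The atoms of a narrow part are determined by the primitive local cuts that meet its boundary.

If $P'$ is not narrow and $|W|\le K$, then the cover constructed above partitions $W$ itself, since its total volume is at most $q_j$. If $W$ is an atom, this cover has a single member. So the atoms containing a vertex $b$ are determined by the primitive local cuts that contain $b$ and those that intersect them, together with their traces on $B_{P'}$.

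### 6.3 Data structure

Each part of level $j$ is a set in a union-find structure. It has a pointer to its parent, a list of its cells, and a list of its boundary vertices with their edges in $F_j$. We keep the lengths of these lists. The part containing a given vertex is found by following pointers from level $0$, using $j+1$ find operations. Each vertex has a list of its atoms on level $j$, with their values.

Level $j$ also stores all primitive local cuts and all flip sets, indexed by their cells. We call them the *stored sets*, and we record which local cuts are optimal. A cell or a part is *free* if its signature is empty. Each parent has a list of its free parts. When level $j$ is up to date, this list has at most one element.

We store all this only for components that meet $Y_j$. Any other component is a single part with empty boundary, and is represented only on the lowest level on which it has no pins.

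A *step* consists of constant time and a constant number of union-find operations.

**Lemma 6.5.** *The stored sets containing a given cell can be enumerated in a $j$-bounded number of steps.*

*Proof.* Grow a set from the cell, abandoning a branch as soon as its volume would exceed $q_j$. For a local cut, make the following choices.

- For every edge of $F_{j-1}\setminus F_{j+1}$ encountered, either cut it or add the cell at its other end. At most $k$ edges are cut.
- For every uncovered vertex of $B_{j+1}$ encountered, choose one of its at most $\Lambda$ atoms, and add the cells that meet this atom. At most $k$ atoms are chosen.

There are at most $(q_j+1)^k\Lambda^k$ branches, and every primitive local cut containing the cell is found in one of them. Flip sets are enumerated in the same way, with fewer than $2k$ cut edges and no atoms. ∎

The *input* of level $j$ consists of the cells, the parents, the atoms of the parents, and the sets $F_{j-1}$, $F_{j+1}$, $Y_{j-1}$, $Y_j$ and $Y_{j+1}$. An *elementary change* creates, splits or merges cells or parents, changes one atom, or adds or removes one element of these sets.

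**Lemma 6.6 (Refresh).** *Suppose that level $j$ is up to date, and its input then undergoes $r$ elementary changes. Assume that either the only change is a new vertex in $Y_j$, or every new part of level $j$ is a union of old ones. Then an operation $\mathsf{refresh}(j)$ brings level $j$ up to date in $r\cdot2^{O(j+1)}$ steps.*

*Proof.* The operation has four stages.

*Stage 1: stored sets.* A cell is *affected* if it was created, split or merged, or if it contains a vertex involved in a changed edge, pin or atom. Only stored sets with an affected cell can appear or disappear. Delete the old ones and enumerate the new ones. Call all of these *modified*.

Two stored sets are *neighbors* if they share a cell or an edge joins them. Each has a $j$-bounded number of neighbors. By Lemma 6.4, it suffices to retest optimality for the modified sets and their neighbors. Call a cell *touched* if it is affected or lies in one of these sets. Untouched cells keep their signatures.

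*Stage 2: parts.* A non-free part lies inside a local cut. So it can be listed from any of its cells in a $j$-bounded number of steps.

If a pin was added, signatures only grow, and the untouched cells of an old part stay together. It therefore suffices to split off the non-free new parts that contain touched cells. We move their cells explicitly to new union-find sets, omitting the move if nothing would be left behind. The parts containing touched cells are then marked as free or non-free.

Otherwise, for each touched non-free cell, unite the old parts that make up its new part. Mark the parts of touched cells as free or non-free. Then, in every parent that was merged or contains a touched cell, unite all free parts. A non-free new part without touched cells was already a part, so the resulting partition is correct.

*Stage 3: edges.* An edge can enter or leave $F_j$ only if it is one of the changed edges, or if the signature at one of its ends has changed. In the second case it is incident with a stored set examined in Stage 1. Test all these edges and update the boundary lists.

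*Stage 4: atoms.* Using Lemma 6.4, recompute the atoms at the following vertices:

- the old and new boundary vertices in stored sets at distance at most $3$, in the neighbor relation, from a modified set;
- the boundary vertices of every narrow part, old or new, that took part in a split or merge or contains a touched cell.

Consider any other boundary vertex $b$. If its part is narrow, then neither its boundary nor the local cuts meeting that boundary have changed. Otherwise, consider the primitive local cuts containing $b$ and those intersecting them. They are unmodified, their cells are untouched, and their incident edges keep their status. They also lie in a common parent both before and after the change. Hence their traces on the boundary of the part of $b$ are unchanged, and so are the atoms containing $b$.

Each stage takes a $j$-bounded number of steps per elementary change. ∎

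The parts and atoms of level $j$ depend only on $G$, the ranks and $Y_j$. If these are unchanged, then $\mathsf{refresh}(j)$ modifies only the stored sets and the lists of free parts. In particular, it does not change the input of any other level.

## 7 Proof of Lemma 3.5

### 7.1 Data structure

Between insertions, we keep
$$Y_j=Z_j\cup B_{j+1}\qquad\text{for all }j\ge0, \tag{3}$$
where the sets $Z_j$ are those of Lemma 3.4. Initially $Y_0=V$ and $Y_1=\emptyset$, and the initialization takes $O(n)$ time. A component meets $Y_j$ exactly when it meets $Z_j$, so no component ever loses its last pin on a level.

**Changing the pins.** Whenever we change $Y_j$ for $j\geq 1$, we call $\mathsf{refresh}(j)$, and then $\mathsf{refresh}(j-1)$ and $\mathsf{refresh}(j+1)$. The last two calls change no parts or atoms.

The operation $\mathsf{pin}(x,j)$ does nothing if $x\in Y_j$. Otherwise it proceeds as follows.

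1. Call $\mathsf{pin}(x,j-1)$.
2. Compute $F(Y_j\cup\{x\})\setminus F_j$ by a trial run of Stages 1 and 3, comparing signatures. This only requires $Y_j\cup\{x\}\subseteq Y_{j-1}$.
3. Call $\mathsf{pin}(y,j-1)$ for every end $y$ of these edges.
4. Add $x$ to $Y_j$ and refresh.

If $x$ is the first pin of level $j$ in its component, we create the parent that represents this component, and treat all its cells as new. By Lemma 6.1, their total volume is $j$-bounded.

The operation $\mathsf{unpin}(x,j)$ applies to $x\in Y_j\setminus(Z_j\cup B_{j+1})$. It removes $x$ from $Y_j$ and refreshes. Then it calls $\mathsf{unpin}(y,j-1)$ for every $y\notin Z_{j-1}$ that has just left $B_j$.

Both operations preserve (NEST). By Corollary 4.4, each makes $O(1)$ recursive calls.

**Inserting an edge.** To insert $e=uv$, we perform five phases.

1. Follow the pointers from $u$ and $v$ to find the least $J$ such that $e$ is $Y_J$-neutral. By the assumption of Lemma 3.5, $J\ge1$.
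2. Call $\mathsf{pin}(u,J-1)$ and $\mathsf{pin}(v,J-1)$.
3. Add $e$ to the graph and to the lists of $F_0,\dots,F_{J-1}$. Call $\mathsf{refresh}(j)$ for $j=J,J-1,\dots,0$, each time with the old cells. Then call it again for $j=1,\dots,J$, to adapt the stored sets to the new cells.
4. For $j=1,\dots,J-1$, in this order, unpin all vertices of $Y_j\setminus(Z_j\cup B_{j+1})$. These are among $u$, $v$ and the vertices that left $B_{j+1}$ in Phase 3.
5. Update the sets $Z_j$, and call $\mathsf{pin}(z,j)$ for every new $z\in Z_j$.

In Phase 3, one end of $e$ may lie in a component that avoids $Y_J$. If the other end lies in a different component, we first unite the former component with the level-$J$ part of the other end, and treat its cells as new. Their total volume is $J$-bounded by Lemma 6.1.

**Correctness.** By Fact 3.2, the sets $F_j$ for $j\ge J$ do not change. Neither do the parts on these levels, apart from the union just described. For a part $P$ of level $j>J$ we have $B_P\subseteq Y_J$. So $e$ is $B_P$-neutral, and the atoms of $P$ are unchanged. Hence the levels above $J$ need no update.

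For $j<J$, both ends of $e$ are in $Y_j$ after Phase 2. So the parts of level $j$ only merge, and $B_j$ only shrinks. Thus (NEST) is preserved, and Lemma 6.6 applies by Remark 6.2. Phases 4 and 5 restore (3).

It remains to verify (DENS) at all intermediate moments. Let $Z_j$ denote the marks before the current insertion. We use two observations.

First, an inequality of the form (DENS) survives one edge insertion with its constant doubled. Indeed, we may split $D$ between the at most two old components that it meets.

Second, (DENS) holds on level $j$ whenever
$$|Y_j\setminus(Z_j\cup B_{j+1})|=O(j+1).\tag{4}$$
To see this, bound $|Z_j\cap D|$ by Lemma 3.4, the first observation and $Z_{j+1}\subseteq Y_{j+1}$, and bound $|B_{j+1}\cap D|$ by Lemma 4.3.

In Phases 2 and 5, condition (4) holds on every level. The only surplus pins are $u$ and $v$, the $O(j)$ new marks, and the $O(1)$ vertices handled by the active call on level $j+1$.

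In Phases 3 and 4, condition (4) continues to hold for $j\ge J-1$. Let $j<J-1$. Until Phase 4 reaches level $j+1$, the set $Y_{j+1}$ is unchanged and $Y_j$ only shrinks, so the first observation applies. By then level $j$ has no surplus pins. From that point on, its only surplus pins are the $O(1)$ vertices released by the active call on level $j+1$, so (4) holds again.

Since (3) is restored after every insertion, the constants do not accumulate. Finally, $Y_0=V$, so the parts of level $0$ are the $k$-edge-connected components. They are changed only by union operations.

### 7.2 Complexity analysis

Assume that the conclusion of the Recourse Lemma holds. Let $\widehat Y_j$ be the set of vertices that belong to $Y_j$ at some moment between insertions.

**Claim 7.1.** *We have $|\widehat Y_j|=O(n/s_j)$.*

*Proof of the claim.* We show by downward induction that $|\widehat Y_j|\le 2n/s_j$ for all $j$ above a constant. For smaller $j$ the claim is trivial. If $s_j>n$, then $\widehat Y_j$ is empty.

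By (3), every vertex of $\widehat Y_j$ belongs to the final set $Z_j$, belongs to $\widehat Y_{j+1}$, or is an end of a $\widehat Y_{j+1}$-relevant edge. The set $\widehat Y_{j+1}$ depends on the ranks, but Lemma 4.5 holds for all sets simultaneously. Hence
$$|\widehat Y_j|\le \frac n{s_j}+O\Big(\frac{n\,(j+1)^{2k}}{s_{j+1}}\Big)=\frac n{s_j}\Big(1+O\Big(\frac{(j+1)^{2k}}{2^{j}}\Big)\Big).$$
This is at most $2n/s_j$ when $j$ is large enough. ◁

Let $c_j$ be the number of insertions with $J>j$. Each of them inserts a $\widehat Y_j$-relevant edge, so
$$c_j=O\big(n(j+1)^{2k}/s_j\big).$$

Let $p_j$ be the number of times that a vertex is added to $Y_j$. Every addition is caused by a new mark, by Phase 2, or by an addition on level $j+1$. So
$$p_j\le|Z_j|+2c_j+O(p_{j+1}).$$
Since $s_i$ grows faster than any exponential function, unrolling this recurrence gives $p_j\le 2^{O(j+1)}n/s_j$.

A bound of the same form holds for every other kind of change on level $j$. Here we use that $s_j/s_{j-1}=2^j$ is $j$-bounded.

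- Every removed pin was added earlier.
- At most $O(p_j)+c_j$ edges enter $F_j$, and at most that many leave it.
- Parts are created only by the initialization and by additions of pins on levels $j-1$ and $j$. Each addition creates a $j$-bounded number of them. The number of merges is at most the number of parts created.
- Adding or removing a pin on level $j$ changes a $j$-bounded number of atoms, and so increases $\Phi(Y_j)$ by a $j$-bounded amount. Changes of atoms in Phase 3 are bounded by Lemma 5.2, because $\Phi(Y_j)$ is nonnegative. It is initially $O(n)$ for $j=0$ and zero otherwise.

The input of level $j$ comes from levels $j-1$, $j$ and $j+1$. It therefore undergoes $2^{O(j+1)}n/s_j$ elementary changes in total. By Lemma 6.6, the total number of steps, including those of Phase 1 and of the trial runs, is
$$\sum_{j\ge0}\frac{2^{O(j+1)}\,n}{2^{j(j+1)/2}}=O(n).$$
These steps take time $O(n\alpha(n))$ [21].

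If the conclusion of the Recourse Lemma fails, the algorithm is still correct. There are $O(\sqrt{\log n})$ nonempty levels, and $c_j\le N$ on each of them. The same computation then gives running time $n^{1+o(1)}$. This happens with probability at most $n^{-c}$, so taking $c\ge1$ also bounds the expected time. This proves Lemma 3.5, and with it Theorem 1.1. ∎

## 8 Conclusions

For every fixed $k$, the $k$-edge-connected components can be maintained under insertions in inverse-Ackermann amortized time. Three questions remain.

- Randomness is used only to break ties between minimum cuts. Can the same bound be achieved deterministically?
- Our dependence on $k$ is large, since the constants of the Sparsity Lemma are fed into the bound on important cuts. Can it be made single-exponential, or polynomial?
- Is there a similar data structure for pairwise $k$-vertex-connectivity? This relation is not transitive, so the answers cannot be stored as a partition.

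## References

[1] F. Adena, M. Henzinger, C. Kern, D. Rutschmann. Incremental exact vertex connectivity. arXiv:2610.21531, 2026.

[2] P. Chalermsook, S. Das, Y. Kook, B. Laekhanukit, Y. P. Liu, R. Peng, M. Sellke, D. Vaz. Vertex sparsification for edge connectivity. SODA 2021.

[3] J. Chuzhoy. On vertex sparsifiers with Steiner nodes. STOC 2012.

[4] M. Cygan, F. V. Fomin, Ł. Kowalik, D. Lokshtanov, D. Marx, M. Pilipczuk, M. Pilipczuk, S. Saurabh. *Parameterized Algorithms*. Springer, 2015.

[5] M. Cygan, D. Lokshtanov, M. Pilipczuk, M. Pilipczuk, S. Saurabh. Minimum bisection is fixed-parameter tractable. *SIAM J. Comput.*, 2019.

[6] Y. Dinitz, R. Nossenson. Incremental maintenance of the 5-edge-connectivity classes of a graph. SWAT 2000.

[7] Y. Dinitz, J. Westbrook. Maintaining the classes of 4-edge-connectivity in a graph on-line. *Algorithmica*, 1998.

[8] M. Fredman, M. Saks. The cell probe complexity of dynamic data structures. STOC 1989.

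[9] Z. Galil, G. F. Italiano. Maintaining the 3-edge-connected components of a graph on-line. *SIAM J. Comput.*, 1993.

[10] L. Georgiadis, G. F. Italiano, E. Kosinas. Computing the 4-edge-connected components of a graph in linear time. ESA 2021.

[11] G. Goranci, M. Henzinger, M. Thorup. Incremental exact min-cut in polylogarithmic amortized update time. *ACM Trans. Algorithms*, 2018.

[12] W. Jin, X. Sun. Fully dynamic $s$-$t$ edge connectivity in subpolynomial time. FOCS 2021.

[13] T. Korhonen. Linear-time algorithms for $k$-edge-connected components, $k$-lean tree decompositions, and more. STOC 2025.

[14] E. Kosinas. Computing the 5-edge-connected components in linear time. SODA 2024.

[15] H. La Poutré. Maintenance of 2- and 3-edge-connected components of graphs II. *SIAM J. Comput.*, 2000.

[16] D. Marx. Parameterized graph separation problems. *Theor. Comput. Sci.*, 2006.

[17] W. Nadara, M. Radecki, M. Smulewicz, M. Sokołowski. Determining 4-edge-connected components in linear time. ESA 2021.

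[18] H. Nagamochi, T. Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. *Algorithmica*, 1992.

[19] M. Pătraşcu, E. D. Demaine. Logarithmic lower bounds in the cell-probe model. *SIAM J. Comput.*, 2006.

[20] R. Seidel. Backwards analysis of randomized geometric algorithms. In *New Trends in Discrete and Computational Geometry*, Springer, 1993.

[21] R. E. Tarjan. Efficiency of a good but not linear set union algorithm. *J. ACM*, 1975.

[22] J. Westbrook, R. E. Tarjan. Maintaining bridge-connected and biconnected components on-line. *Algorithmica*, 1992.

## A Proof of Lemma 3.4

**Cyclic orders.** We use a variant of the standard Euler tour representation. The edges that join two components when inserted form a spanning forest, and we detect them by union-find. Every component carries a cyclic order of its vertices. When a forest edge $uv$ arrives, we open the order containing $v$ just before $v$, and insert it right after $u$.

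By induction, the two sides of every forest edge are cyclic intervals. Let $D$ be a subset of a component. If exactly one of two consecutive vertices is in $D$, then the forest path between them contains an edge of $\delta(D)$. Each forest edge separates at most two consecutive pairs. Hence $D$ is a union of at most $\max\{1,d(D)\}$ intervals.

**Promotions.** Fix $j$ and put $b=2^{j+2}$. Restrict the cyclic order of a component to $Z_j$. A *gap* is a maximal run of elements outside $Z_{j+1}$. If the component avoids $Z_{j+1}$, its whole list is one gap, starting at an arbitrary element.

Whenever a gap has more than $2b$ elements, we *promote* its $(b+1)$-st element to $Z_{j+1}$. So all gaps have at most $2b$ elements between insertions. Together with the bound on the number of intervals, this gives the second property.

After a forest edge, we first repair the gaps at the splice and then process the new elements of $Z_j$ one at a time. The splice creates at most two gaps, of total size at most $4b$, and at most three promotions repair them. Each new element causes at most one more promotion. The third property follows by induction on $j$.

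**Number of promotions.** Give a component that avoids $Z_{j+1}$ a potential equal to its number of elements of $Z_j$. In every other component, give a gap of size $g$ the potential $\max\{0,g-b\}$.

A new element of $Z_j$ adds at most $1$ to the potential, and a promotion removes $b+1$. A splice increases the potential only if both components meet $Z_{j+1}$, and then by at most $b$.

The number of such splices is at most the number of times that a component receives its first promotion. Each of these events involves more than $2b$ elements of $Z_j$, and no element is involved twice. So there are at most $|Z_j|/(2b)$ such splices. Therefore
$$|Z_{j+1}|\le\frac{3|Z_j|}{2(b+1)}\le\frac{|Z_j|}{2^{j+1}},$$
which gives the first property.

**Running time.** For every component and every $j$, store the elements of $Z_j$ in a circular doubly linked list. The lists of level $j$ are spliced only when both components meet $Z_j$, which happens at most $|Z_j|$ times.

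For each such splice, and for each new element of $Z_j$, we scan the surrounding gaps in time $O(2^j)$. This finds the required promotions and the corresponding positions in the lists of level $j+1$. The total time is $\sum_j O(2^j|Z_j|)=O(n)$, in addition to $O(N)$ union-find operations. ∎
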